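\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[T1]{fontenc}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\spt}{spt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Epsilon-nets of random planar sets for lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every small $\epsilon>0$ there is a finite set $X\subset\RR^2$ such that any subset of $X$ meeting all lines with at least $\epsilon|X|$ points of $X$ has size at least
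\[
(1-o(1))\,\frac1\epsilon\log\frac1\epsilon .
\]
This answers a question of N. Alon, and the constant $1$ is best possible. The examples are random subsets of a grid. The proof combines a finite approximation of the families of lines that a set can miss with exponential moment estimates.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\RR^2$ be finite and $0<\epsilon<1$. A line is called heavy if it contains at least $\epsilon|X|$ points of $X$, and a set $S\subset X$ is called an $\epsilon$-net (for lines) if it meets every heavy line. Let $N(\epsilon)$ be the least integer such that every finite planar set has an $\epsilon$-net with at most $N(\epsilon)$ points. Throughout, $|\cdot|$ denotes cardinality and logarithms are natural.

The notion was introduced for general set systems by Haussler and Welzl \cite{hw}, in connection with range searching. They proved that systems of bounded VC-dimension have $\epsilon$-nets of size $O(\epsilon^{-1}\log\epsilon^{-1})$. Koml\'os, Pach and Woeginger \cite{kpw} showed that the logarithm is needed for some abstract systems. For half-planes and discs it can be removed, see \cite{kpw,msw}.

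For lines the upper bound is elementary. If $\epsilon|X|\le2$, take $S=X$. Otherwise, counting pairs of points shows that there are at most $2\epsilon^{-2}$ heavy lines. Choose $\lceil\epsilon^{-1}\log\epsilon^{-1}\rceil$ points of $X$ independently and uniformly. On average they miss at most $2/\epsilon$ heavy lines, and we add one point for each of these. Hence
\begin{equation}\label{upper}
N(\epsilon)\le\frac1\epsilon\log\frac1\epsilon+\frac2\epsilon+1 .
\end{equation}

The problem of lower bounds goes back to Matou\v sek, Seidel and Welzl \cite{msw}. Alon \cite{a} used the density Hales--Jewett theorem to show that $\epsilon N(\epsilon)$ is unbounded. Pach and Tardos \cite{pt} then proved that the full logarithm is needed for some other geometric systems, such as half-spaces in $\RR^4$. For lines, Balogh and Solymosi \cite{bso} obtained the lower bound $\epsilon^{-1}(\log\epsilon^{-1})^{1/3-o(1)}$ by the container method. The best bound known to us is
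\[
N(\epsilon)\ge\frac c\epsilon\left(\frac{\log\epsilon^{-1}}{\log\log\epsilon^{-1}}\right)^{1/2},
\]
due to Balogh and Samotij \cite{bsa}. The following question comes from \cite{a}, see also \cite{bsa}: is it true that
\[
\liminf_{\epsilon\to0}\frac{N(\epsilon)}{\epsilon^{-1}\log\epsilon^{-1}}>0\,?
\]

The answer is yes, and \eqref{upper} is asymptotically exact.

\begin{theorem}\label{answer}
As $\epsilon\to0$, we have
\[
N(\epsilon)=(1+o(1))\,\frac1\epsilon\log\frac1\epsilon .
\]
\end{theorem}

The probabilistic part of the proof shares a pattern with Chen's work \cite{c} on the distribution of random Cantor sets on tubes, which builds on \cite{ss}. There a random set is shown to have small intersection with all members of a large family of test sets. A geometric lemma reduces the family to a finite one, an exponential moment estimate handles each remaining member, and this is done at every scale. Here the test sets are the places where the lines missed by a candidate $\epsilon$-net accumulate. Since the random set occupies little of any such place, we can spread the candidate out without making it much worse. Once it is spread out, Jensen's inequality bounds its size.

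Several ideas are borrowed. Random subsets of grids were used for this problem in \cite{bso,bsa}. Describing a set by a small part of it is the principle of the container method \cite{bms,st}, and replacing a subset of a random set by a diffuse function is in the spirit of the transference argument of \cite{cg}. The use of complex analysis in Lemma \ref{finite} comes from lossy population recovery \cite{ms,psw}.

Section \ref{model} describes the random sets and reduces Theorem \ref{answer} to one lemma. Section \ref{geometric} gives the estimates which depend only on the grid. Section \ref{probabilistic} combines them with the randomness of the set and proves that lemma.

\section{Random grid sets and their transversals}\label{model}

Write $[n]=\{1,\dots,n\}$. For a large integer $m$ put
\[
L=\log m,\qquad k=\lceil L^2\rceil,\qquad D=\lfloor m/k^2\rfloor,\qquad V=[k]\times[m].
\]
Let $\LL$ be the family of the sets
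\[
\{(i,ui+v):i\in[k]\},\qquad u\in[D],\quad v\in[m-kD].
\]
Each of them is the intersection of $V$ with a line, and we simply call them lines. Every line has $k$ points, two lines share at most one point, every point lies on at most $D$ lines, and
\begin{equation}\label{count}
(1-1/k)Dm\le|\LL|\le Dm .
\end{equation}
A subset of $V$ is a transversal if it meets every member of $\LL$.

Let $\xi_x$, $x\in V$, be independent and uniform on $[0,1]$. For a constant $K\ge1$ define the random set
\[
X(K)=\{x\in V:\xi_x\le KL/k\}.
\]

\begin{remark}
The column $\{1\}\times[m]$ is a transversal with only $m$ points. So it is essential below that the transversal lies inside the random set. In particular we claim nothing about weak $\epsilon$-nets, whose points may be anywhere in the plane.
\end{remark}

\noindent\textbf{Standing assumption:} We fix $K\ge1$ and $0<\delta<1/10$, write $X=X(K)$, and take $m$ sufficiently large in terms of $K$ and $\delta$. An event holds with high probability if its probability tends to $1$ as $m\to\infty$.

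\begin{theorem}\label{transversal}
With high probability, every transversal $S\subset X$ satisfies $|S|\ge(1-7\delta)\,m\log m$.
\end{theorem}

For $B\subset V$ and $g:V\to[0,\infty)$ let
\[
\|g\|=\frac1m\sum_{x\in V}g(x),\qquad
\Psi(B,g)=\frac1{|\LL|}\sum_{\substack{\ell\in\LL\\ \ell\cap B=\emptyset}}\exp\Big(-\sum_{x\in\ell}g(x)\Big).
\]
We call $g$ a weight if $0\le g\le\log2$. One may think of $B$ as opaque and of $g$ as partly transparent, so that $\Psi$ is the proportion of lines which get through. By Jensen's inequality,
\begin{equation}\label{jensen}
\Psi(B,g)\ge\Psi(B,g/t)^t\qquad(t\ge1).
\end{equation}
Theorem \ref{transversal} follows by comparing the two estimates below.

\begin{lemma}\label{main}
There is $\sigma=\sigma(\delta)>0$ such that the following hold with high probability.
\begin{enumerate}
\item[(i)] If $B\subset X$, $|B|\le\sigma Lm$, and $g$ is a weight with $\|g\|\le L$, then
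\[
\Psi(B,g)\ge m^{-4\delta}e^{-\|g\|}.
\]
\item[(ii)] If $S\subset X$ is a transversal with $|S|\le Lm$, then there are a set $B\subset S$ with $|B|\le\sigma Lm$ and a weight $g$ such that
\[
\|g\|\le(1+\delta)|S|/m,\qquad\Psi(B,g)\le m^{-1+\delta}.
\]
\end{enumerate}
\end{lemma}

We postpone the proof of Lemma \ref{main} to Section \ref{probabilistic} and first derive the two theorems.

\begin{proof}[Proof of Theorem \ref{transversal}]
Assume (i) and (ii), and let $S\subset X$ be a transversal with $|S|<(1-7\delta)Lm$. The pair given by (ii) has $\|g\|\le(1-6\delta)L$. Then (i) gives $\Psi(B,g)\ge m^{-1+2\delta}$, which contradicts (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{answer}]
By \eqref{upper} only the lower bound is needed. Take
\[
K=\frac6{\delta^2},\qquad m=\Big\lfloor\frac{1-\delta}{(1+\delta)\epsilon}\Big\rfloor .
\]
For $\ell\in\LL$ the variable $|X\cap\ell|$ is binomial with mean $KL$. By Chernoff's bound it is less than $(1-\delta)KL$ with probability at most $e^{-\delta^2KL/2}=m^{-3}$. Also $|\LL|\le m^2$ and $\EE|X|=KLm$. So with high probability $|X|\le(1+\delta)KLm$, and
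\[
|X\cap\ell|\ge(1-\delta)KL\ge\epsilon|X|\qquad\text{for all }\ell\in\LL .
\]
In this case every $\epsilon$-net of $X$ is a transversal. Theorem \ref{transversal} now gives $N(\epsilon)\ge(1-7\delta)m\log m$ for all small $\epsilon$. As $\delta$ is arbitrary, the theorem follows.
\end{proof}

The next example shows why non-constant weights have to be allowed.

\begin{example}
Let $K\ge3$, so that with high probability every line meets $X$. Let $S_1=X(1)$, and let $S_2$ be the part of $X$ in the first $\lceil k/K\rceil$ columns. Each of these sets misses a given line with probability at most $1/m$. Thus with high probability each has $(1+o(1))Lm$ points and misses at most $m$ lines. Adding a point of $X$ on each missed line gives two transversals of asymptotically minimal size. The first is spread evenly over the grid, while the second is concentrated on a proportion $1/K$ of it.
\end{example}

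\section{Geometric part}\label{geometric}

The set $X$ plays no role in this section. For a function $f$ on $V$ and $y\in V$ define
\[
\Phi(f)=\frac1{|\LL|}\sum_{\ell\in\LL}\prod_{x\in\ell}(1-f(x)),\qquad
d_f(y)=\frac1D\sum_{\ell\ni y}\ \prod_{x\in\ell\setminus\{y\}}(1-f(x)).
\]
On functions with values in $[0,1]$, the quantity $\Phi$ is non-increasing in $f$, and it vanishes when $f=1$ on a transversal. If $f=1$ on $B$ and $f=1-e^{-g}$ elsewhere, then $\Phi(f)=\Psi(B,g)$. We write $\spt f=\{x:f(x)\ne0\}$.

To transfer the amount $t$ from $x$ to $y$ means to replace $f$ by $f-t\one_x+t\one_y$.

\begin{lemma}\label{transfer}
Let $f:V\to[0,1]$, $0\le t\le1$ and $x\ne y$. Then
\[
\Phi(f-t\one_x+t\one_y)\le\Phi(f)+\frac2m\max\{d_f(x)-d_f(y),0\}.
\]
\end{lemma}

\begin{proof}
Expanding the products, we see that the transfer changes $|\LL|\Phi(f)$ by
\[
tD\,(d_f(x)-d_f(y))-t^2\sum_{\ell\ni x,y}\ \prod_{z\in\ell\setminus\{x,y\}}(1-f(z)).
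\]
The last sum is non-negative, and $D/|\LL|\le2/m$ by \eqref{count}.
\end{proof}

The next two lemmas say that $d_f$ can be recovered from partial information about $f$. Both rest on the fact that the sets $\ell\setminus\{y\}$, $\ell\ni y$, are pairwise disjoint.

\begin{lemma}\label{finite}
Let $0<\rho\le1/2$ and $0<\lambda\le L$. There is a family $\Gamma(\rho,\lambda)$ of at most
\[
\Big(\frac{ek}{2\rho\lambda}\Big)^{2\rho\lambda m}
\]
functions $V\to[0,1]$ with the following property. For every $f:V\to[0,1]$ with $\|f\|\le\lambda$ there is $h\in\Gamma(\rho,\lambda)$ such that
\[
|d_f(y)-d_h(y)|\le2m^{-\rho/5}\qquad\text{for all }y\in V.
\]
\end{lemma}

\begin{proof}
Call $Z\subset V$ a sample of $f$ if $|Z|\le2\rho\lambda m$ and
\begin{equation}\label{sample}
|d_{w\one_Z}(y)-d_{\rho wf}(y)|\le m^{-1/5}
\end{equation}
for all $y\in V$ and all complex $w$ with $|w-1|\le1$.

We first show that every $f$ as in the statement has a sample. Put each $x$ into $Z$ independently with probability $\rho f(x)$. The size bound holds with probability at least $1/2$ by Markov's inequality. For $0\le j<k$ let $n_{y,j}$ be the number of lines $\ell\ni y$ for which $\ell\setminus\{y\}$ contains exactly $j$ points of $Z$. It is a sum of at most $D$ independent indicators, so Hoeffding's inequality gives
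\[
\PP\big(|n_{y,j}-\EE n_{y,j}|>D^{3/4}\big)\le2e^{-2\sqrt D}.
\]
There are only $k^2m$ pairs $(y,j)$, so some $Z$ of the allowed size avoids all these events. We have
\[
d_{w\one_Z}(y)=\frac1D\sum_jn_{y,j}(1-w)^j,\qquad
d_{\rho wf}(y)=\frac1D\sum_j(\EE n_{y,j})(1-w)^j .
\]
Since $kD^{-1/4}\le m^{-1/5}$, this $Z$ satisfies \eqref{sample}.

Now suppose that $f,h:V\to[0,1]$ have a common sample. Fix $y$ and consider the polynomial
\[
F(w)=\tfrac12\big(d_{wf}(y)-d_{wh}(y)\big).
\]
If $|w-1|\le1$ and $0\le t\le1$, then $|1-wt|\le1$. Hence $|F|\le1$ on the disc $|w-1|\le1$. By \eqref{sample}, $|F|\le m^{-1/5}$ on the disc $|w-\rho|\le\rho$. Thus the holomorphic function $F(1/\zeta)$ is bounded by $1$ for $\operatorname{Re}\zeta\ge1/2$, and by $m^{-1/5}$ for $\operatorname{Re}\zeta\ge1/(2\rho)$. Hadamard's three lines theorem at $\zeta=1$ gives
\[
|F(1)|\le\big(m^{-1/5}\big)^{\rho/(1-\rho)}\le m^{-\rho/5}.
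\]

For each set $Z$ which is a sample of some function, put one such function into $\Gamma(\rho,\lambda)$. The bound on $|\Gamma(\rho,\lambda)|$ follows from $|V|=km$ and the inequality
\begin{equation}\label{binomial}
\sum_{j\le z}\binom nj\le\Big(\frac{en}z\Big)^z\qquad(0<z\le n).
\end{equation}
\end{proof}

The error in Lemma \ref{finite} is too large when $\Phi$ is close to $1/m$. In that range we forget only a small part of $f$, and obtain an error which decreases with $\Phi$.

Let $M\ge2$ be an integer, $\eta=1/M$, and
\[
\Lambda=\{j\eta:j\in[M]\}\cup\Big\{\frac{j\eta}{1-\eta/2}:j\in[M]\Big\}.
\]
For $A\subset V$, let $f^A$ be equal to $\min\{f,1-\eta\}$ on $A$ and to $f$ elsewhere.

\begin{lemma}\label{forget}
Let $f:V\to\{0,\eta,2\eta,\dots,1\}$ and $A\subset\spt f$ with $|A|\ge32M$. There are a set $O\subset A$ with $|O|\ge\eta|A|/4$ and a function $h:V\to\Lambda\cup\{0\}$ with $\spt h=(\spt f)\setminus O$ such that
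\begin{equation}\label{variance}
\sum_{y\in V}\big(1-f^A(y)\big)\big(d_h(y)-d_f(y)\big)^2\le4k^3\Phi(f^A).
\end{equation}
\end{lemma}

\begin{proof}
Put each point of $A$ into $O$ independently with probability $\eta/2$. Let $h=0$ on $O$, $h=f/(1-\eta/2)$ on $A\setminus O$, and $h=f$ outside $A$. The values $h(x)$ are independent with means $f(x)$, so $\EE d_h(y)=d_f(y)$. We claim that
\[
\EE(1-h(x))^2\le1-f^A(x)\qquad\text{for all }x\in V.
\]
This is clear outside $A$. For $x\in A$ the left side is at most $(1-f(x))^2+\eta f(x)^2$. This equals $\eta$ if $f(x)=1$, and is at most $1-f(x)$ if $f(x)\le1-\eta$. The claim follows.

The terms of the sum defining $d_h(y)$ are independent, so
\[
\EE\big(d_h(y)-d_f(y)\big)^2\le\frac1{D^2}\sum_{\ell\ni y}\ \prod_{x\in\ell\setminus\{y\}}(1-f^A(x)).
\]
Therefore the left side of \eqref{variance} has mean at most
\[
k|\LL|D^{-2}\Phi(f^A)\le2k^3\Phi(f^A),
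\]
and \eqref{variance} holds with probability at least $1/2$. The binomial variable $|O|$ has mean $\eta|A|/2\ge16$. By Chebyshev's inequality it is at least half its mean with probability at least $3/4$. So some outcome has both properties.
\end{proof}

\section{Probabilistic part}\label{probabilistic}

As in \cite[Section 4]{c}, we estimate the intersection of the random set with one test set by an exponential moment, and then sum over the finite families of Section \ref{geometric}.

\begin{lemma}\label{moment}
Let $R$ contain each point of a finite set $T$ independently with probability $p\in(0,1]$. Then $\PP(|R\cap T|\ge s)\le2^{|T|}p^s$ for every $s>0$.
\end{lemma}

\begin{proof}
We have $\EE\,p^{-|R\cap T|}=(2-p)^{|T|}$. Apply Markov's inequality.
\end{proof}

We begin with part (i) of Lemma \ref{main}. Fix an integer $j_0\ge30$ with $9(2/3)^{j_0}\le\delta$, and put
\[
\sigma=3^{-j_0},\qquad\lambda_j=2^{-j}L,\qquad s_j=3^{-j}Lm .
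\]
Let $J$ be the least integer with $s_J\le\delta m/4$. Then $J>j_0$ and $3^J<12L/\delta$. Since $\log2/\log3<2/3$, we get
\begin{equation}\label{scales}
2^j\le L^{2/3}\quad\text{and}\quad\lambda_j\ge L^{1/3}\qquad(j\le J).
\end{equation}

\begin{lemma}\label{top}
With high probability the following holds. For every $j_0\le j<J$ and every $f:V\to[0,1]$ with $\|f\|\le2\lambda_j$, there is $T\subset V$ such that $|T|\ge2s_j$, $|T\cap X|\le s_j/3$ and
\[
d_f(x)\le d_f(y)+4e^{-5\lambda_j}\qquad\text{for all }x\notin T,\ y\in T.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{finite} with $\rho=25\cdot2^{-j}$ and $\lambda=2\lambda_j$, and call the resulting family $\Gamma_j$. Here $m^{-\rho/5}=e^{-5\lambda_j}$ and $2\rho\lambda=100\cdot4^{-j}L$. By \eqref{scales} we have $ek/(2\rho\lambda)\le L^3$. As $j\ge30$, it follows that
\[
|\Gamma_j|\le L^{300(3/4)^js_j}\le L^{s_j/8}.
\]
For each $h\in\Gamma_j$ fix a set $T_h$ of $\lceil2s_j\rceil$ points at which $d_h$ is largest. These sets do not depend on $X$, so Lemma \ref{moment} gives
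\[
\PP(|T_h\cap X|\ge s_j/3)\le8^{s_j}(K/L)^{s_j/3}\le L^{-s_j/4}.
\]
The sum of these probabilities over all $j$ and $h$ is at most $JL^{-\delta m/32}$, which tends to zero. When none of the events occurs, take $T=T_h$, where $h$ is the function that Lemma \ref{finite} assigns to $f$.
\end{proof}

\begin{corollary}\label{first}
The conclusion of Lemma \ref{top} implies part (i) of Lemma \ref{main}.
\end{corollary}

\begin{proof}
For a weight $g$ put $w_j(g)=\|g\|+9s_j/m$. We prove the following by downward induction on $j\in[j_0,J]$. If $B\subset X$, $|B|\le s_j$, and $g$ is a weight with $w_j(g)\le2\lambda_j$, then
\begin{equation}\label{induction}
\Psi(B,g)\ge2\exp\big(-(1+\delta)w_j(g)-\delta\lambda_j\big).
\end{equation}

Let $j=J$. By \eqref{count}, a uniformly chosen line $\ell$ contains a given point with probability at most $(1+\delta/4)/m$. So $\ell$ misses $B$ with probability at least $1-\delta/3$. Conditioned on this, $\sum_{x\in\ell}g(x)$ has mean at most
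\[
\frac{1+\delta/4}{1-\delta/3}\,\|g\|\le(1+\delta)\|g\|.
\]
Jensen's inequality gives $\Psi(B,g)\ge\frac12e^{-(1+\delta)\|g\|}$. This implies \eqref{induction}, because $e^{\delta\lambda_J}\ge4$ by \eqref{scales}.

Let $j<J$. Start with $f=1$ on $B$ and $f=1-e^{-g}\le1/2$ elsewhere. Then $\|f\|\le w_j(g)\le2\lambda_j$, and transfers do not change $\|f\|$. As long as $f=1$ at more than $s_j/3$ points of $B$, do the following. Take the set $T$ of Lemma \ref{top} for the current $f$. Choose $x\in B\setminus T$ with $f(x)=1$, and a point $y\in T\setminus X$ which has not been chosen before. Transfer $1/4$ from $x$ to $y$.

The point $x$ exists because $|T\cap X|\le s_j/3$. The point $y$ exists because $|T\setminus X|>s_j$ and there are at most $s_j$ transfers. By Lemma \ref{transfer}, the whole procedure increases $\Phi(f)$ by at most $8Le^{-5\lambda_j}$, which is at most $2e^{-3\lambda_j}$ by \eqref{scales}.

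At the end let $B'=\{f=1\}\subset B$. Then $|B'|\le s_{j+1}$, and $f\le3/4$ outside $B'$. Put $g'=-\log(1-f)$ outside $B'$ and $g'=0$ on $B'$, so that $g'/2$ is a weight. For each transfer we have $g'(x)=\log4$ and $g'(y)\le g(y)+\log2$. Hence $\|g'\|\le\|g\|+3s_j/m$, and
\[
w_{j+1}(g'/2)\le\tfrac12\|g\|+\tfrac32s_j/m+3s_j/m=\tfrac12w_j(g)\le2\lambda_{j+1}.
\]
By \eqref{jensen} and the induction hypothesis,
\begin{align*}
\Psi(B,g)&\ge\Psi(B',g'/2)^2-2e^{-3\lambda_j}\\
&\ge4\exp\big(-(1+\delta)w_j(g)-\delta\lambda_j\big)-2e^{-3\lambda_j}.
\end{align*}
Since $(1+\delta)w_j(g)+\delta\lambda_j\le3\lambda_j$, this proves \eqref{induction}.

Finally let $B$ and $g$ be as in part (i), and put $t=2^{j_0}$. Then $|B|\le s_{j_0}$ and $t\,w_{j_0}(g/t)\le\|g\|+\delta L\le2L$. So \eqref{induction} applies to $(B,g/t)$ with $j=j_0$, and \eqref{jensen} gives
\[
\Psi(B,g)\ge\exp\big(-(1+\delta)(\|g\|+\delta L)-\delta L\big)\ge m^{-4\delta}e^{-\|g\|}.\qedhere
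\]
\end{proof}

We turn to part (ii). Fix integers $r$ and $M\ge2$ with
\[
2^{-r}<\delta,\qquad\frac{M+r}{M-1}\le1+\delta .
\]
With $\eta=1/M$ as before, put
\[
a=\frac{\sigma Lm}{r+1},\qquad b=\Big\lfloor\frac{\eta a}{24}\Big\rfloor,\qquad
\beta=\frac{\eta\sigma}{48(r+1)},\qquad I=\Big\lceil\frac{M+r}\beta\Big\rceil .
\]
Then $b\ge\beta Lm$, and $r,M,\beta,I$ depend only on $\delta$. To keep the number of test sets small, we shall take the points which receive mass from an increasing sequence of random sets.

\begin{lemma}\label{exchange}
There are constants $K=K_0<K_1<\dots<K_I$, depending only on $K$ and $\delta$, such that with high probability the sets $X_i=X(K_i)$ have the following property. Let $i\in[I]$, and let $f:V\to\{0,\eta,\dots,1\}$ satisfy
\[
\spt f\subset X_i,\qquad|(\spt f)\setminus X_{i-1}|\le b.
\]
Let $A\subset X\cap\spt f$ with $|A|\ge a$. Then there are $x\in A$ and $y\in X_i\setminus X_{i-1}$ such that $f(y)=0$ and
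\begin{equation}\label{cost}
\Phi(f-\eta\one_x+\eta\one_y)\le\Phi(f)+k^2m^{-3/2}\,\Phi(f^A)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $K_{i-1}$ has been chosen, and let $K_i>K_{i-1}$ be a constant to be fixed below. With high probability $b\le|X_i|\le2K_iLm$. Condition on such a set $X_i$. Then $X_{i-1}$ contains each of its points independently with probability $p=K_{i-1}/K_i$.

Consider the functions $h:V\to\Lambda\cup\{0\}$ with $\spt h\subset X_i$ and $|X_i\setminus\spt h|\ge4b$. For each of them fix a set $T_h$ of $4b$ points of $X_i\setminus\spt h$ at which $d_h$ is largest. This choice does not depend on $X_{i-1}$. Call $h$ bad if
\[
|(\spt h)\setminus X_{i-1}|\le b\qquad\text{and}\qquad|T_h\cap X_{i-1}|\ge2b.
\]
If $h$ is bad, then $\spt h$ has a partition $Z\cup Z'$ with $Z\subset X_{i-1}$ and $|Z'|\le b$. Fix $h$ and a partition. Since $Z$ and $T_h$ are disjoint, Lemma \ref{moment} gives
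\[
\PP\big(Z\subset X_{i-1},\ |T_h\cap X_{i-1}|\ge2b\ \big|\ X_i\big)\le p^{|Z|}\,16^bp^{2b}.
\]
We sum over $Z$, $Z'$ and the values of $h$, using $|\Lambda|\le2M$ and \eqref{binomial}. The conditional probability that a bad function exists is at most
\[
(1+2Mp)^{|X_i|}\Big(\frac{2Me|X_i|}b\Big)^b16^bp^{2b}
\le\Big(e^{4MK_{i-1}/\beta}\cdot\frac{64eMK_{i-1}^2}{\beta K_i}\Big)^b .
\]
Choose $K_i$ so large that this is at most $2^{-b}$. Since $I$ is constant, with high probability there is no bad function for any $i\in[I]$. Assume this from now on.

Given $f$ and $A$, take $O$ and $h$ from Lemma \ref{forget}. Then $|O|\ge6b$ and $O\subset X_i\setminus\spt h$, so $T_h$ is defined. As $h$ is not bad, the set $T_h\setminus X_{i-1}$ has at least $2b$ points. It is disjoint from $\spt h$ and from $O$, so $f$ vanishes on it. The set $O\setminus T_h$ also has at least $2b$ points.

On both of these sets $1-f^A\ge\eta$. By \eqref{variance} we can choose $x\in O\setminus T_h$ and $y\in T_h\setminus X_{i-1}$ such that at both points
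\[
(d_h-d_f)^2\le\frac{4k^3\Phi(f^A)}{2b\eta}\le\frac{k^3\Phi(f^A)}m .
\]
The definition of $T_h$ gives $d_h(x)\le d_h(y)$. Hence
\[
d_f(x)-d_f(y)\le2\big(k^3\Phi(f^A)/m\big)^{1/2},
\]
and \eqref{cost} follows from Lemma \ref{transfer}, as $k\ge16$.
\end{proof}

\begin{corollary}\label{second}
The conclusion of Lemma \ref{exchange} implies part (ii) of Lemma \ref{main}.
\end{corollary}

\begin{proof}
Let $S\subset X$ be a transversal with $|S|\le Lm$. We shall make at most $(M+r)|S|\le Ib$ transfers, each of the amount $\eta$, from points of $S$ to distinct points $y_1,y_2,\dots$ outside $X$. Let $Y$ denote the set of the points $y_n$ chosen so far. At all times $f=\eta$ on $Y$ and $\spt f\subset S\cup Y$.

The $n$th transfer is given by Lemma \ref{exchange} with $i=\lceil n/b\rceil$. The conditions on $\spt f$ hold, since $S$ and $y_1,\dots,y_{(i-1)b}$ lie in $X_{i-1}$, and the other points of $Y$, fewer than $b$ in number, lie in $X_i$. By \eqref{cost}, any run of at most $km$ transfers during which $\Phi(f^A)\le P$ increases $\Phi(f)$ by at most $k^3(P/m)^{1/2}$. Accordingly we put
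\[
P_q=k^6m^{-1+2^{-q}},\qquad\text{so that}\qquad k^3(P_q/m)^{1/2}=P_{q+1}.
\]

We first construct, for $q=0,\dots,r$, sets $B_q\subset S$ and $Y_q$ with $|B_q|\le qa$ and $|Y_q|\le q|S|$ such that
\[
f_q=\one_{B_q}+(1-\eta)\one_{S\setminus B_q}+\eta\one_{Y_q}
\]
satisfies $\Phi(f_q)\le P_q$. For $q=0$ take both sets empty, and note that $P_0\ge1$.

Given $B_q$ and $Y=Y_q$, reset $f$ to $\one_S+\eta\one_{Y_q}$. Then $\Phi(f)=0$, since $S$ is a transversal. Make transfers with
\[
A=\{x\in S\setminus B_q:f(x)=1\}
\]
as long as $|A|\ge a$. There are at most $|S|\le km$ of them. Throughout we have $f^A\ge f_q$, and so $\Phi(f^A)\le P_q$. At the end therefore $\Phi(f)\le P_{q+1}$. Put $B_{q+1}=B_q\cup A$ and $Y_{q+1}=Y$. The final function is then $f_{q+1}$, as required.

Next start from $f=f_r$, and make transfers with
\[
A=\{x\in S\setminus B_r:f(x)>0\}
\]
as long as $|A|\ge a$. There are at most $M|S|\le km$ of them, and now $f^A=f$. As long as $\Phi(f)\le4P_r$, the accumulated increase of $\Phi(f)$ is at most $2P_{r+1}\le2P_r$. By induction on the number of transfers, $\Phi(f)\le3P_r$ throughout.

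At the end put $B=B_r\cup A$ and $g=-\log(1-\eta)\one_Y$. Then $|B|\le(r+1)a=\sigma Lm$, the function $g$ is a weight, and
\[
\|g\|\le\frac{|Y|}{(M-1)m}\le\frac{M+r}{M-1}\cdot\frac{|S|}m\le(1+\delta)\frac{|S|}m .
\]
Since $\one_B+\eta\one_Y\ge f$, we conclude that
\[
\Psi(B,g)=\Phi(\one_B+\eta\one_Y)\le3P_r\le m^{-1+\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
Take $\sigma=3^{-j_0}$ as above. With high probability the conclusions of Lemmas \ref{top} and \ref{exchange} hold together. On this event Corollary \ref{first} gives (i), and Corollary \ref{second} gives (ii).
\end{proof}

\end{document}
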